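\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.03in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\newtheorem*{question*}{Question}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\kk}{\Bbbk}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\sVec}{\mathsf{sVec}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sQ}{\mathsf{Q}}
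\newcommand{\hh}{\mathsf{h}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ext}{{\textstyle\bigwedge}}

\begin{document}

\title{Three-manifold invariants of non-semisimple modular tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Hennings--Lyubashenko invariants of closed $3$-manifolds in characteristic zero. The invariant of a modular tensor category, and more generally of any unimodular finite ribbon category for which it is defined, is the Reshetikhin--Turaev invariant of a ribbon fusion category multiplied by a power of the order of the first homology. The reason is that, modulo negligible morphisms, the coend splits as the tensor product of a cosemisimple Hopf algebra and an exterior algebra. For small quantum groups we identify both factors, and so extend the known relation between the Hennings and Witten--Reshetikhin--Turaev invariants from $\mathfrak{sl}_2$ to all simple Lie algebras.
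\end{abstract}

\maketitle

\section{Introduction}

A modular tensor category (MTC) is a non-degenerate finite ribbon category. It need not be semisimple, and the supply of non-semisimple examples has grown quickly. Besides small quantum groups and Drinfeld centers, it includes the categories of local modules over commutative exact algebras constructed by Shimizu and Yadav \cite{SY}, extending \cite{LW}. It also includes the module categories of strongly finite vertex operator algebras \cite{McR}, and categories that are not Witt equivalent to any semisimple one \cite{OU}.

One of the main reasons for constructing MTCs, and a stated motivation of \cite{SY}, comes from topology. Every MTC $\C$ gives an invariant $\tau_\C$ of closed oriented $3$-manifolds. This is the Reshetikhin--Turaev invariant \cite{RT} when $\C$ is semisimple, and it is due to Hennings \cite{Hen} and Lyubashenko \cite{Lyu} in general. This raises the following question.

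\begin{question*}
Which invariants of closed $3$-manifolds arise from non-semisimple MTCs? Do they see anything that semisimple categories and homology do not?
\end{question*}

Write $\hh(M)=|H_1(M;\mathbb Z)|$ if this group is finite, and $\hh(M)=0$ otherwise. Ohtsuki \cite{Oht} and Kerler \cite{Ker98} showed that the non-semisimple invariants vanish when $\hh(M)=0$. For the small quantum group of $\mathfrak{sl}_2$, their computations suggested that the invariant is $\hh(M)$ times the $SO(3)$ Witten--Reshetikhin--Turaev invariant. This was proved by Chen, Kuppum and Srinivasan \cite{CKS}, and an $SU(2)$ version by Chen, Yu and Zhang \cite{CYZ}. Powers of $\hh(M)$ also appear for exterior algebras \cite{Ker03} and in computations for symplectic fermions \cite{BGR}. These results use explicit formulas for the algebras involved. In this article we answer the question for all MTCs in characteristic zero.

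\subsection*{Main results}
The ground field $\kk$ is algebraically closed of characteristic zero, and the background is recalled in Section~\ref{sec:prelim}. The invariant $\tau_\C$ is built from a Hopf algebra $F\in\C$, the coend. We analyze $F$ in three steps.

\underline{Semisimplification}: Scalars can be computed modulo negligible morphisms, so we may replace $F$ by its image $H$ in the semisimplification $\cS$ of $\C$. The matrix coefficients of objects of $\cS$ span a Hopf subalgebra $H_0\subset H$, which is proper when $\C$ is not semisimple.

\underline{Splitting}: In Section~\ref{sec:split} we show that the Hopf pairing stays non-degenerate on $H_0$, and that $H=H_0\otimes B$ with $B$ transparent, commutative and cocommutative. It follows that $B$ is an exterior algebra. Its contribution to the invariant is a Pfaffian.

\underline{Condensation}: In Section~\ref{sec:fusion} we pass to modules over a commutative algebra that trivializes the M\"uger center of $\cS$. The result is a fusion category, and the contribution of $H_0$ is its Reshetikhin--Turaev invariant.

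These steps give the following theorem, which covers the non-modular case as well.

\begin{maintheorem}\label{thm:A}
Let $\A$ be a unimodular finite ribbon category whose Gauss sums are non-zero, for example an MTC. There exist an integer $d\ge0$, a ribbon fusion category $\D$ and a $\kk$-linear ribbon functor $\A\to\D$ such that
\[
\tau_\A(M,\Gamma)=\hh(M)^d\,\tau_\D(M,\Gamma)
\]
for every closed connected oriented $3$-manifold $M$ and every framed $\A$-colored link $\Gamma\subset M$.
\end{maintheorem}

Here $0^0=1$, the integral of $\A$ is suitably scaled (this matters only if $d=0$), and $\Gamma$ may be empty. The functor is not exact in general. Theorem~\ref{thm:A} applies in particular to the Hennings invariant of every finite-dimensional unimodular ribbon Hopf algebra for which that invariant is defined. In the modular case we can say more.

\begin{maintheorem}\label{thm:B}
For an MTC $\C$, the data in Theorem~\ref{thm:A} can be chosen as follows.
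\begin{enumerate}
\item[(a)] A transparent simple object of $\D$ is either $\unit$ or an invertible object $\Pi$ with dimension $-1$ and trivial twist.
\item[(b)] The image of $F$ in $\D$ is a tensor product of Hopf algebras $\big(\bigoplus_Y Y^*\otimes Y\big)\otimes\ext V$. Here $Y$ runs over the simple objects of $\D$ modulo $\Pi$, and $V$ is odd of dimension $2d$. Moreover, $d=0$ if and only if $\C$ is semisimple.
\item[(c)] In each block $\fb$ of $\C$ that has a simple object of non-zero dimension, choose such an object $X_\fb$. Let $r_\fb$ be the dimension of the component of $X_\fb\otimes X_\fb^*$ in the block of $\unit$. Then $r_\fb\neq0$, and $\tau_\D$ is computed in $\C$ by coloring the surgery link with
\[
\sum_\fb\frac{\dim X_\fb}{r_\fb}\,X_\fb .
\]
\end{enumerate}
\end{maintheorem}

In Section~\ref{sec:uq} we identify both factors for small quantum groups.

\begin{maintheorem}\label{thm:C}
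Let $\fg$ be a simple complex Lie algebra with $N$ positive roots. Let $q$ be a root of unity of odd order $\ell$ greater than the Coxeter number. Assume that $\ell$ is prime to the determinant of the Cartan matrix, and to $3$ in type $G_2$. Then
\[
\tau_{u_q(\fg)}(M)=\hh(M)^{N}\,\tau^{P\fg}_q(M),
\]
where $\tau_q^{P\fg}$ is the Witten--Reshetikhin--Turaev invariant defined by the root lattice.
\end{maintheorem}

\subsection*{Relation to prior work}
For $\fg=\mathfrak{sl}_2$, Theorem~\ref{thm:C} is the theorem of \cite{CKS}. The idea of comparing the two kinds of invariants through the semisimple quotient goes back to Kerler \cite{Ker97}. Virelizier \cite{Vir} showed that Reshetikhin--Turaev invariants of that quotient come from Kirby elements of the coend. Theorem~\ref{thm:A} goes in the other direction, starting from the integral. Lemma~\ref{lem:blocks} uses Hopf links colored by projective objects, as in \cite{GR}. The shape of the answer was suggested by the physical expectation that, at a generic point of its Higgs branch, a theory becomes a product of free fields and a residual theory; compare \cite{BMR}.

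\subsection*{Outlook}
Theorem~\ref{thm:A} shows that no construction of MTCs in characteristic zero, by local modules or otherwise, yields Hennings--Lyubashenko invariants that separate more closed manifolds than fusion categories and $\hh$ do. It does not cover the renormalized invariants of \cite{DGGPR} for general links with projective colors, and it does not describe the full mapping class group representations. Further questions are listed in Section~\ref{sec:questions}.

\section{Preliminaries}\label{sec:prelim}

We follow the conventions of \cite{EGNO}. The braiding is $c$, the twist is $\theta$, and $c^2_{X,Y}=c_{Y,X}c_{X,Y}$. An object $X$ is \emph{transparent} if $c^2_{X,Y}=\id$ for all $Y$. Traces and dimensions in a ribbon category are the categorical ones.

\subsection{Hopf algebras}\label{subsec:hopf}
Let $(K,\mu,\eta,\Delta,\varepsilon)$ be a Hopf algebra in a braided tensor category, and put $K^+=\ker\varepsilon$. We use two results from \cite{BKLT,Tak}.
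\begin{enumerate}
\item[(H1)] There are an invertible object $J$ and a morphism $\lambda:K\to J$, the \emph{cointegral}, such that $(\id\otimes\lambda)\Delta=\eta\otimes\lambda$ and the pairing $\lambda\mu$ is non-degenerate.
\item[(H2)] For a right Hopf module $X$ over $K$, the action $X^{\mathrm{co}K}\otimes K\to X$ is an isomorphism.
\end{enumerate}

\subsection{The coend}\label{subsec:coend}
See \cite{Lyu,KL,BV} for the following. Let $\C$ be a finite ribbon category and $F=\int^XX^*\otimes X$, with structure maps $i_X:X^*\otimes X\to F$. These correspond to morphisms $\delta_X:X\to X\otimes F$. Braiding the copies of $F$ to the right in $\delta_{X_1}\otimes\dots\otimes\delta_{X_n}$ gives
\[
\delta_{X_1,\dots,X_n}:X_1\otimes\dots\otimes X_n\to X_1\otimes\dots\otimes X_n\otimes F^{\otimes n}.
\]
Every natural endomorphism of $X_1\otimes\dots\otimes X_n$ equals $(\id\otimes\varphi)\delta_{X_1,\dots,X_n}$ for a unique functional $\varphi:F^{\otimes n}\to\unit$, and composition corresponds to convolution. In particular $\End(\id_\C)=\Hom(F,\unit)$. Similarly, a morphism $X\otimes U\to X\otimes U'$ that is natural in $X$ equals $(\id\otimes\xi)(\delta_X\otimes\id)$ for a unique $\xi:F\otimes U\to U'$.

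The object $F$ is a Hopf algebra, with morphisms $v:F\to\unit$ and $\omega:F\otimes F\to\unit$, such that $\delta$ is a coaction and
\begin{equation}\label{eq:coend}
\delta_{X\otimes Y}=(\id\otimes\mu)\delta_{X,Y},\qquad
\theta_X=(\id\otimes v)\delta_X,\qquad
c^{-2}_{X,Y}=(\id\otimes\omega)\delta_{X,Y}.
\end{equation}
The twist axiom becomes the convolution identity
\begin{equation}\label{eq:v}
v\otimes v=\omega*(v\mu).
\end{equation}
The morphism $\omega$ is a Hopf pairing. In Sweedler notation, which here involves no braiding,
\begin{equation}\label{eq:pairing}
\omega(xy,z)=\omega(y,z_{(1)})\,\omega(x,z_{(2)}),
\end{equation}
and likewise in the other variable.

The \emph{character} $\ch_X:\unit\to F$ is the partial trace of $\delta_X$. We have $\ch_{X\otimes Y}=\ch_X\ch_Y$ and $z\circ\ch_X=\tr(z_X)$ for $z\in\End(\id_\C)$. More generally, taking the partial trace of a natural endomorphism over its last factor $Y$ amounts to inserting $\ch_Y$ in the last argument of its functional. The map $\ch:\mathrm{Gr}(\C)\otimes\kk\to\Hom(\unit,F)$ is well defined and injective \cite{Shi17}.

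\begin{lemma}\label{lem:coend}
\textup{(a)} We have $\Delta=(\id\otimes\mu)(c_{F,F}\otimes\id)(\id\otimes\delta_F)\Delta$.

\textup{(b)} There is a natural isomorphism $\sigma_Y:F\otimes Y\to Y\otimes F$ with $\sigma_\unit=\id$ and $\mu\sigma_F=\mu$.
\end{lemma}
\begin{proof}
Both facts are well known. Naturality of $\delta$ gives $\delta_{X\otimes F}\delta_X=(\delta_X\otimes\id)\delta_X$, and expanding both sides gives (a). For (b), define
\[
\sigma_Y(i_X\otimes\id)=(\id\otimes i_X)(c_{Y,X^*}^{-1}\otimes\id)(\id\otimes c_{X,Y}).
\]
Dinaturality of $i$ with respect to $c_{X,W}$ gives $\mu\sigma_F(i_X\otimes i_W)=\mu(i_X\otimes i_W)$.
\end{proof}

\subsection{Invariants of 3-manifolds}\label{subsec:inv}
A framed pure braid $\beta$ on $n$ strands acts naturally on $X_1\otimes\dots\otimes X_n$. It therefore defines a functional $\varphi_\beta:F^{\otimes n}\to\unit$. The framed pure braid group is generated by the full twists on consecutive strands $i,\dots,j$ with $i\le j$. The functional of such a twist is
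\begin{equation}\label{eq:twist}
\varepsilon^{\otimes(i-1)}\otimes v\mu^{(j-i+1)}\otimes\varepsilon^{\otimes(n-j)},
\end{equation}
where $\mu^{(m)}$ is the product of $m$ factors. Thus $\varphi_\beta$ is given by a formula that involves only the bialgebra $F$ and the functional $v$.

Let $\Gamma$ be a colored framed link in $M$. The manifold $M$ is obtained by surgery on the closure of a framed pure braid, and $\Gamma$ can be braided while this braid is kept fixed \cite{LR97,LR06}. So $(M,\Gamma)$ is presented by the closure of $\gamma\beta$, where $\beta$ is a framed pure braid on $k+n$ strands and $\gamma$ is a braid on the first $k$ strands. The first $k$ strands are colored by $X_1,\dots,X_k$ and close up to $\Gamma$. The last $n$ close up to the surgery link. Let $Q$ be the linking matrix of the surgery link, and let $n_\pm$ be its numbers of positive and negative eigenvalues. Then $\hh(M)=|\det Q|$.

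Suppose that $\C$ is unimodular. Then $F$ has a non-zero two-sided integral $\Lambda:\unit\to F$, unique up to a scalar \cite{KL,ShiU}. If the \emph{Gauss sums} $g_\pm=v^{\pm1}\circ\Lambda$ are non-zero, then
\begin{equation}\label{eq:tau}
\tau_\C(M,\Gamma)=g_+^{-n_+}g_-^{-n_-}\,
\tr\big(\gamma\circ(\id\otimes\varphi_\beta)(\delta_{X_1,\dots,X_k}\otimes\Lambda^{\otimes n})\big)
\end{equation}
is the Hennings--Lyubashenko invariant, normalized so that $\tau_\C(S^3)=1$. Rescaling $\Lambda$ by $a$ multiplies it by $a^{b_1(M)}$. For a ribbon fusion category we take $\Lambda=\sum_Y\dim(Y)\ch_Y$, summed over the simple objects, and \eqref{eq:tau} is the Reshetikhin--Turaev invariant.

\subsection{Characters and blocks}\label{subsec:blocks}
Let $\C$ be an MTC. Then $\omega$ is non-degenerate \cite{Shi19}, $\C$ is unimodular, $g_\pm\ne0$, and $\lambda=\omega(\Lambda\otimes\id)$ is a cointegral \cite{KL}. The map
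\[
\Phi:\Hom(\unit,F)\to\End(\id_\C),\qquad\alpha\mapsto\omega(\id\otimes\alpha),
\]
is an isomorphism of commutative algebras. The endomorphism $\Phi_Y:=\Phi(\ch_Y)$ acts on $X$ by the partial trace of $c^{-2}_{X,Y}$ over $Y$.

The projective objects of $\C$ carry a \emph{modified trace} $t_P:\End(P)\to\kk$ \cite{GR}. It is cyclic, it is compatible with partial traces, and the pairings $(f,g)\mapsto t_P(fg)$ are non-degenerate.

\begin{lemma}\label{lem:blocks}
Every $\alpha\in\Hom(\unit,F)$ is the sum of a linear combination of characters and a nilpotent element. Consequently, two indecomposable objects lie in the same block if and only if every $\Phi_Y$ has the same eigenvalue on both.
\end{lemma}
\begin{proof}
Let $L_i$ be the simple objects and $P_i$ their projective covers. Let $P$ be projective, $a$ a natural endomorphism of $-\otimes P$, and $f\in\End(X)$. An $f$-stable composition series of $X$ induces a split filtration of $X\otimes P$. Hence
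\begin{equation}\label{eq:filtration}
t_{X\otimes P}\big((f\otimes\id)a_X\big)=\sum_i\tr\big(f\mid\Hom(P_i,X)\big)\,t_{L_i\otimes P}(a_{L_i}).
\end{equation}

Let $\widehat\alpha\in\End(\id_\C)$ be the functional $\lambda\mu(\id\otimes\alpha)$. By (H1), the map $\alpha\mapsto\widehat\alpha$ is injective. By \eqref{eq:coend}, $(\widehat{\ch_Y\alpha})_X$ is the partial trace of $\widehat\alpha_{X\otimes Y}$ over $Y$.

The cointegral property shows that $F$ coacts trivially on the image of $\lambda_X$. This image is therefore transparent, and so it is a multiple of $\unit$. Thus $\lambda$ vanishes on $P_i$ unless $L_i=\unit$, in which case it is a non-zero composite $P_i\to\unit\to P_i$. This composite kills the radical of $\End(P_i)$, so its modified trace $\kappa$ is non-zero. We obtain
\[
t_P(\widehat{\ch_Y})=t_{P\otimes Y}(\lambda)=\kappa\dim\Hom(P,Y^*).
\]
After subtracting a combination of characters from $\alpha$, we may therefore assume that $t_P(\widehat\alpha)=0$ for all projective $P$. For projective $P,P'$ and $f\in\End(P')$, equation \eqref{eq:filtration} then gives
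\[
t_{P'}\big(f\circ\widehat{\ch_P\alpha}\big)=t_{P'\otimes P}\big((f\otimes\id)\widehat\alpha\big)=0 .
\]
Hence $\ch_P\alpha=0$, and $\Phi_P\Phi(\alpha)=0$ for all projective $P$.

It remains to show that for each indecomposable projective $P'$ some $\Phi_P$ is non-zero on $P'$. Then $\Phi(\alpha)$ is non-invertible, hence nilpotent, on every such $P'$. Since $\kk$ has characteristic zero, $\ch_{P'}\neq0$, and so $\Phi_{P'}\ne0$. Choose an indecomposable projective $P$ and $f\in\End(P)$ with
\[
0\ne t_P(f\Phi_{P'})=t_{P\otimes P'}\big((f\otimes\id)c^{-2}_{P,P'}\big).
\]
By \eqref{eq:filtration} this expression vanishes for nilpotent $f$, so we may take $f=\id$. By cyclicity, $t_{P'}(\Phi_P)=t_P(\Phi_{P'})\neq0$. This proves the first assertion. The second follows because the blocks correspond to the primitive idempotents of $\End(\id_\C)$.
\end{proof}

\section{The coend modulo negligible morphisms}\label{sec:split}

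Throughout this section and the next, $\C$ is an MTC. We identify the M\"uger center of its semisimplification in Section~\ref{subsec:transparent}, split the coend in Section~\ref{subsec:splitting}, and determine the second factor in Section~\ref{subsec:exterior}.

\subsection{Setup}
Let $\cS$ be the quotient of $\C$ by the negligible morphisms. It is a semisimple ribbon category whose simple objects are the indecomposable objects of $\C$ of non-zero dimension \cite{EO}. There may be infinitely many of them. The ribbon functor $\C\to\cS$ is full and surjective on objects.

Let $H$ be the image of $F$ in $\cS$. It is a Hopf algebra of finite length with a non-degenerate Hopf pairing $\omega$. By fullness, $\delta$ and $\sigma$ are natural on $\cS$. Equations \eqref{eq:coend}--\eqref{eq:pairing} and Lemma~\ref{lem:coend} remain true, although $H$ no longer has a universal property.

Let $H_0\subset H$ be the sum in $\cS$ of the images of all the $i_X$. It suffices to take simple $X$. This is the smallest subobject such that every $\delta_X$ lands in $X\otimes H_0$, and it is a Hopf subalgebra. Let $\E\subset\cS$ be the tensor subcategory of objects on which the coaction is trivial. By \eqref{eq:coend}, these objects are transparent and have trivial twist.

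\subsection{Transparent objects}\label{subsec:transparent}

\begin{lemma}\label{lem:haar}
Let $p:H_0\to K$ be a surjection of Hopf algebras. Then $K$ has a cointegral $\lambda_K:K\to\unit$ with the following property. For simple $X\in\cS$, the morphism $\lambda_Kp\,i_X$ is $\ev_X$ if $K$ coacts trivially on $X$, and is zero otherwise.
\end{lemma}
\begin{proof}
Take $\lambda_K:K\to J$ as in (H1). The morphism $(\id\otimes\lambda_Kp)\delta_X$ lands in $X^{\mathrm{co}K}\otimes J$. For simple $X$ it therefore vanishes unless the coaction is trivial, and in that case $p\,i_X=\eta\,\ev_X$. The morphisms $p\,i_X$ are jointly surjective, so $\lambda_K\eta\ne0$. Hence $J\cong\unit$, and we normalize $\lambda_K\eta=1$.
\end{proof}

We write $\lambda_0$ for this cointegral of $H_0$ itself. It acts on each $X\in\cS$ as the projection onto the largest subobject $X^\E$ that lies in $\E$.

\begin{proposition}\label{prop:center}
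For a simple object $X$ of $\cS$ the following are equivalent: \textup{(a)} $X\in\E$; \textup{(b)} $X$ is transparent in $\cS$; \textup{(c)} $X$ lies in the block of $\unit$ in $\C$.
\end{proposition}
\begin{proof}
We have seen that (a) implies (b). Under (b), the trace of $\Phi_Y$ on $X$ is $\dim X\dim Y$. So the eigenvalue of $\Phi_Y$ on $X$ is $\dim Y$, as it is on $\unit$, and (c) follows from Lemma~\ref{lem:blocks}.

Assume (c). Extend $\lambda_0$ to $H$ by semisimplicity, and lift it to $z:F\to\unit$ by fullness. Then $z$ has eigenvalue $1$ on $\unit$, and hence on $X$. Thus $\lambda_0\circ\ch_X=\dim X\neq0$, which gives (a).
\end{proof}

\begin{proposition}\label{prop:nondeg}
The restriction of $\omega$ to $H_0\otimes H_0$ is non-degenerate.
\end{proposition}
\begin{proof}
The pairing $H_0\otimes H\to\unit$ defines a Hopf algebra morphism $p$ from $H$ to the dual Hopf algebra $H_0^\vee$. By \eqref{eq:coend} and the definition of $H_0$, an object $Y$ is transparent if and only if the coaction $(\id\otimes p)\delta_Y$ is trivial. By Proposition~\ref{prop:center}, $H_0$ and its quotient $K=p(H_0)$ thus coact trivially on the same simple objects. Lemma~\ref{lem:haar} gives $\lambda_0=\lambda_Kp$. So $\lambda_0$ vanishes on the ideal $\ker(p|_{H_0})$. Since $\lambda_0\mu$ is non-degenerate, this ideal is zero. Comparing lengths, $p|_{H_0}$ is an isomorphism.
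\end{proof}

\subsection{The splitting}\label{subsec:splitting}

\begin{theorem}\label{thm:split}
There is a commutative and cocommutative Hopf subalgebra $B\subset H$, lying in $\E$, such that the multiplication $H_0\otimes B\to H$ is an isomorphism of Hopf algebras. Under this isomorphism, $v=v|_{H_0}\otimes v|_B$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:nondeg}, $\pi=(p|_{H_0})^{-1}p$ is a Hopf algebra projection $H\to H_0$. Define subalgebras
\[
B=\ker\big((\id\otimes\pi)\Delta-\id\otimes\eta\big),\qquad
B'=\ker\big((\pi\otimes\id)\Delta-\eta\otimes\id\big).
\]
By \eqref{eq:pairing} and the non-degeneracy of $\omega$ on $H$, these are the right orthogonal complements of $H_0^+H$ and $HH_0^+$, respectively. Lemma~\ref{lem:coend}(b) shows that $HU=UH$ for every subobject $U\subset H$. Hence $B=B'$. By coassociativity, $\Delta(B)\subset H\otimes B$ and $\Delta(B')\subset B'\otimes H$. So $B$ is a sub-bialgebra.

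Apply $\id\otimes\pi$ to the identity in Lemma~\ref{lem:coend}(a) and restrict to $B$. The left side becomes $\id\otimes\eta$. Since $B=B'$, the right side becomes $(\id\otimes\pi)\delta_B$, and this equals $\delta_B$ because $\delta_B$ lands in $B\otimes H_0$. Thus $B\in\E$. Restricting the same identity to $B$ without applying $\pi$ now gives $\Delta=c_{B,B}\Delta$ on $B$.

In $\C$, the natural automorphism $\sigma_Yc_{F,Y}^{-1}$ of $Y\otimes F$ has the form $(\id\otimes\xi)(\delta_Y\otimes\id)$. Taking $Y=\unit$ shows that $\xi(\eta\otimes\id)=\id$. Hence $\sigma_Y=c_{H,Y}$ in $\cS$ for all $Y\in\E$. By Lemma~\ref{lem:coend}(b), $\mu c_{H,B}=\mu$ on $H\otimes B$. That is, $B$ is central in $H$.

By (H2), the multiplication $B\otimes H_0\to H$ is an isomorphism. As $B$ is central and transparent, the multiplication $H_0\otimes B\to H$ is an isomorphism of bialgebras. In particular, $B$ is a Hopf algebra. Finally, $\omega=\varepsilon\otimes\varepsilon$ on the subcoalgebra $H_0\otimes B$ of $H\otimes H$, so the claim about $v$ follows from \eqref{eq:v}.
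\end{proof}

\subsection{The exterior factor}\label{subsec:exterior}
The length of $X^{\otimes n}$ in $\cS$ is at most $\mathrm{FPdim}_\C(X)^n$. Deligne's theorem \cite{Del}, \cite[\S9.11]{EGNO} says that a symmetric tensor category over $\kk$ with at most exponential growth of this kind admits a symmetric tensor functor to super vector spaces. Fix such a functor $\sF:\E\to\sVec$. It preserves traces, because the twist of $\E$ is trivial.

\begin{proposition}\label{prop:exterior}
We have $\sF(B)=\ext V$ for a purely odd space $V$ of primitive elements.
\end{proposition}
\begin{proof}
By the Cartier--Kostant theorem, a finite-dimensional commutative and cocommutative Hopf superalgebra has the form $\kk[G]\otimes\ext V$ with $G$ a finite abelian group. We must show that $G$ is trivial.

The algebra map $\varepsilon\otimes\id:H_0\otimes B\to B$ induces a surjection $\Hom_\C(\unit,F)\to\Hom_\cS(\unit,B)$ that sends $\ch_X$ to $\dim X$. By Lemma~\ref{lem:blocks}, the algebra $\Hom_\cS(\unit,B)$ is local. For large $j$, the algebra $B$ is the direct sum of the ideal $(B^+)^j$ and its annihilator, as one checks after applying the exact faithful functor $\sF$. If $G$ were non-trivial, both ideals would be non-zero, and $\Hom_\cS(\unit,B)$ would contain a non-trivial idempotent.
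\end{proof}

\section{The associated fusion category}\label{sec:fusion}

We now trivialize $\E$ by the method of Brugui\`eres \cite{Bru} and M\"uger \cite{Mug}. Since $\E$ may be infinite and need not be Tannakian, the semisimplicity and finiteness of the result have to be proved.

\subsection{Orthogonality of characters}
For $X\in\cS$, let $R_X=(X\otimes X^*)^\E$. This is a subalgebra of $X\otimes X^*$. By Proposition~\ref{prop:center}, the number
\[
r(X):=\dim R_X=\lambda_0(\ch_X\ch_{X^*})
\]
is the dimension of the component of $X\otimes X^*$ in the block of $\unit$.

\begin{lemma}\label{lem:orth}
Let $X,Y\in\cS$ be simple.
\begin{enumerate}
\item[(a)] If they lie in the same block of $\C$, then $\ch_X/\dim X=\ch_Y/\dim Y$ in $\cS$.
\item[(b)] If they lie in different blocks, then $\lambda_0(\ch_X\ch_{Y^*})=0$.
\item[(c)] We have $r(X)\ne0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Each $z\in\End(\id_\C)$ takes the same value on the two sides. These functionals exhaust $\Hom_\cS(H,\unit)$, and so they separate the elements of $\Hom_\cS(\unit,H)$.

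(b) If the pairing is non-zero, then $X$ is a summand of $W\otimes Y$ for some $W\in\E$. In $\cS$ we have $z_{W\otimes Y}=\id\otimes z_Y$. So every $z$ has the same eigenvalue on $X$ and on $Y$.

(c) Since $\cS$ is semisimple, $\Hom(\unit,H_0)$ is spanned by characters of simple objects, and $\lambda_0\mu$ is non-degenerate on it. Also $\ch_X\neq0$, because $\varepsilon\circ\ch_X=\dim X$. Hence $\lambda_0(\ch_Y\ch_{X^*})\ne0$ for some simple $Y$. Now apply (b) and then (a).
\end{proof}

\subsection{Condensation}
Let $A\in\mathrm{Ind}(\E)$ be the image of $\kk$ under the right adjoint of $\sF$. It is a commutative algebra, transparent and with trivial twist. Hence the free $A$-modules $X\otimes A$ with $X\in\cS$ form a ribbon category. Let $\D$ be its idempotent completion. We use the same letter for an object of $\cS$ and its image in $\D$, so that
\begin{equation}\label{eq:homD}
\Hom_\D(X,Y)=\Hom(X,Y\otimes A)=\sF\big((Y\otimes X^*)^\E\big)_{\mathrm{even}}.
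\end{equation}
On $\E$, the functor to $\D$ is $\sF$. The objects of $\E$ thus become sums of copies of $\unit$ and of an odd line $\Pi$, which is transparent with dimension $-1$ and trivial twist. If $\E$ is Tannakian, then $\Pi$ does not occur, and references to it below should be ignored. Since $H$ coacts trivially on $A$, the coaction $\delta$ extends naturally to $\D$. By \eqref{eq:homD}, $\lambda_0$ acts on objects of $\D$ as the projection onto the sum of all copies of $\unit$ and $\Pi$.

\begin{lemma}\label{lem:ss}
The category $\D$ is semisimple.
\end{lemma}
\begin{proof}
It suffices to show that $\End_\D(X)=\sF(R_X)_{\mathrm{even}}$ is semisimple for all $X\in\cS$. The trace form on this algebra is non-degenerate, because $R_X$ is an orthogonal summand of $X\otimes X^*$.

First let $X$ be simple, so that $\Hom(R_X,\unit)$ is spanned by the trace. The trace of left multiplication on $R_X$ is another morphism $R_X\to\unit$, and its value on the unit is $r(X)$. For $f\in\End_\D(X)$ we conclude that
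\[
\mathrm{str}\big(f\cdot{}\mid\sF(R_X)\big)=\frac{r(X)}{\dim X}\,\tr(f).
\]
By Lemma~\ref{lem:orth}(c), nilpotent elements of $\End_\D(X)$ have trace zero.

For general $X$, let $e_j$ be the projections onto the simple summands of $X$ in $\cS$. If $f$ lies in the radical of $\End_\D(X)$, then each $e_jfe_j$ is nilpotent, so $\tr(f)=0$. By non-degeneracy of the trace form, the radical is zero.
\end{proof}

The simple objects of $\D$ have non-zero dimension. Hence $Y\otimes\Pi\not\cong Y$ for simple $Y$. Let $I$ be a set of representatives of the simple objects modulo tensoring with $\Pi$, with $\unit\in I$. Let $C_Y\subset H_0$ be the image of $i_Y$. Note that $C_{Y\otimes\Pi}=C_Y$ and $\ch_{Y\otimes\Pi}=-\ch_Y$, and that
\begin{equation}\label{eq:orthD}
\lambda_0(\ch_{Y^*}\ch_{Y'})=\delta_{Y,Y'}\qquad(Y,Y'\in I).
\end{equation}

\begin{proposition}\label{prop:fusion}
In $\D$ we have $H_0=\bigoplus_{Y\in I}C_Y$, and each $i_Y:Y^*\otimes Y\to C_Y$ is an isomorphism. In particular, $\D$ is a fusion category, the $\ch_Y$ with $Y\in I$ form a basis of $\Hom_\D(\unit,H_0)$, and $\Hom_\D(\Pi,H_0)=0$. The transparent simple objects of $\D$ are $\unit$ and $\Pi$.
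\end{proposition}
\begin{proof}
The subobjects $C_Y$ span $H_0$. Let $Y,Y'\in I$. If $Y\ne Y'$, then $\lambda_0$ acts on $Y^*\otimes Y'$ by zero, so $\lambda_0\mu(i_{Y^*}\otimes i_{Y'})=0$. If $Y=Y'$, it acts by the projection onto $\unit$. In this case $\lambda_0\mu(i_{Y^*}\otimes i_{Y})$ is $(\dim Y)^{-1}$ times a tensor product of two duality pairings, up to braidings, and so it is non-degenerate. It follows that the $i_Y$ are injective and their images are independent. The set $I$ is finite because $H_0$ has finite length.

If $Y$ is simple and transparent, then $\omega(\id\otimes\ch_Y)=\dim(Y)\varepsilon$ on $H_0$. By Proposition~\ref{prop:nondeg}, $\ch_Y=\dim(Y)\eta$. So $Y$ is $\unit$ or $\Pi$.
\end{proof}

\section{Proof of the main results}\label{sec:main}

Let $\A$ be as in Theorem~\ref{thm:A}. If $\A$ is modular, put $\C=\A$. Otherwise, let $\C$ be the Drinfeld center of $\A$. A unimodular finite ribbon category is spherical in the sense of Douglas, Schommer-Pries and Snyder \cite{SS}, so its center is an MTC for the induced pivotal structure \cite{Shi23}.

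In both cases we have a ribbon functor $\A\to\C$. It induces a morphism of Hopf algebras $F_\A\to F_\C$ between the coends, compatible with $\delta$ and $v$. We apply Sections~\ref{sec:split} and~\ref{sec:fusion} to $\C$ and work in $\D$, where
\[
H=H_0\otimes B=\Big(\bigoplus_{Y\in I}C_Y\Big)\otimes\ext V.
\]
Let $K\subset H$ be the image of $F_\A$, and let $\alpha:\unit\to K$ be the image of the integral of $\A$. Then $K$ is a Hopf subalgebra and $\alpha$ is an integral of $K$. It is non-zero, since $v\circ\alpha=g_+$. The objects $Y$ for which $\delta_Y$ lands in $Y\otimes K$ form a fusion subcategory $\D_\A\subset\D$. This subcategory contains $\Pi$ and the image of $\A$.

\subsection{Splitting the integral}

\begin{lemma}\label{lem:integral}
Let $\Omega=\sum_Y\dim(Y)\ch_Y$, summed over the simple objects of $\D_\A$. Then $\alpha=\Omega\otimes b$, where $b$ spans the top exterior power of a subspace $V'\subset V$. If $\A$ is modular, then $\D_\A=\D$ and $V'=V$.
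\end{lemma}
\begin{proof}
By Proposition~\ref{prop:fusion}, $\alpha=\sum_{Y\in I}\ch_Y\otimes b_Y$ for some even elements $b_Y\in\ext V$. Since $K$ is a subcoalgebra, it is the direct sum of its intersections with the subcoalgebras $C_Y\otimes B$. For the same reason, it is stable under the contractions $(\id\otimes f)\Delta$ of the factor $B$ by functionals $f$. In particular, $\ch_Y\otimes b_Y\in K$ for each $Y$.

Suppose that $b_Y\neq0$. Contracting with a functional dual to the component of highest degree turns $b_Y$ into $1$, so $\ch_Y\in K$. The morphism $\Delta\circ\ch_Y$ is a non-degenerate copairing on $C_Y\cong Y^*\otimes Y$. Hence $C_Y\subset K$, that is, $Y\in\D_\A$.

If $Y\in I$ lies in $\D_\A$, then $\ch_{Y^*}\alpha=\dim(Y)\alpha$. Applying $\lambda_0\otimes\id$ and using \eqref{eq:orthD} gives $b_Y=\dim(Y)b_\unit$. Thus $\alpha=\Omega\otimes b$, where $b$ is a non-zero multiple of $b_\unit$.

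Finally, $K\cap B$ is a Hopf subalgebra of $\ext V$, so it equals $\ext V'$ for some $V'\subset V$. It contains $b$, and its augmentation ideal annihilates $b$. So $b$ spans the top exterior power of $V'$. In the modular case $K=H$.
\end{proof}

By Theorem~\ref{thm:split}, $g_+=v(\Omega)v(b)$. So $v(b)\neq0$, and we rescale the integral of $\A$ to make $v(b)=1$.

\subsection{The contribution of the exterior algebra}
Let $\beta$ and $Q$ be as in Section~\ref{subsec:inv}, and write $\beta$ as a word in the twists \eqref{eq:twist}. This word defines functionals $\varphi_\beta^{H}$, $\varphi^{H_0}_\beta$ and $\varphi_\beta^B$ on tensor powers of $H$, $H_0$ and $B$.

\begin{lemma}\label{lem:pfaffian}
The space $V'$ has even dimension $2d$. We have $v^{-1}(b)=(-1)^d$ and
\[
\varphi^B_\beta(1^{\otimes k}\otimes b^{\otimes n})=(\det Q)^d .
\]
\end{lemma}
\begin{proof}
The convolution algebra of $(\ext V')^{\otimes m}$ is the algebra of polynomials in $m$ odd variables $x_1,\dots,x_m$ with values in $V'$. Composition with $\mu$ is the substitution $x\mapsto x+y$. The functional $v$ is even with constant term $1$, so $v=\exp(w)$ for an even polynomial $w$ without constant term. Since $\omega$ is a Hopf pairing, $\log\omega$ is additive in each variable, hence bilinear. By \eqref{eq:v},
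\[
\langle x,y\rangle:=w(x+y)-w(x)-w(y)
\]
is bilinear. Setting $y=x$ shows that the component $w_j$ of degree $j>2$ satisfies $(2^j-2)w_j=0$. So $w(x)=\frac12\langle x,x\rangle$.

The twist on the strands $i,\dots,j$ has the functional $\exp w(x_i+\dots+x_j)$. Its linking matrix has entries $1$ on these strands and $0$ elsewhere. Linking matrices add under composition of pure braids. So, when the variables of the first $k$ strands are set to zero, $\varphi_\beta^B$ becomes
\[
\exp\Big(\tfrac12\sum_{i,j=1}^nQ_{ij}\langle x_i,x_j\rangle\Big).
\]
The value on $b^{\otimes n}$ is the top coefficient. Up to a factor independent of $Q$, it is the Pfaffian of $Q\otimes W$, where $W$ is the skew-symmetric matrix of $w$. The equation $v(b)=1$ forces $W$ to be invertible, so $\dim V'=2d$. From $\det(Q\otimes W)=(\det Q)^{2d}(\det W)^n$ we see that the value is a constant multiple of $(\det Q)^d$. Taking $Q$ to be the identity shows that the constant is $v(b)^n=1$. The case $Q=(-1)$ gives $v^{-1}(b)$.
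\end{proof}

\subsection{Finishing the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The functor $\A\to\C\to\cS\to\D$ is ribbon. So \eqref{eq:tau} for $\A$ can be evaluated in $\D$, with $H$ and $\alpha$ in place of $F$ and $\Lambda$. By Theorem~\ref{thm:split} and \eqref{eq:twist}, we have $\varphi^H_\beta=\varphi_\beta^{H_0}\otimes\varphi_\beta^B$ once the transparent factors $B$ are collected. The coactions of $X_1,\dots,X_k$ land in $H_0$. By Lemmas~\ref{lem:integral} and~\ref{lem:pfaffian}, the trace in \eqref{eq:tau} equals
\[
(\det Q)^d\;\tr\big(\gamma\circ(\id\otimes\varphi^{H_0}_\beta)(\delta_{X_1,\dots,X_k}\otimes\Omega^{\otimes n})\big).
\]
The second factor is the colored link invariant in $\D_\A$, with every surgery component colored by $\sum_Y\dim(Y)Y$. In the same way, $g_\pm=(\pm1)^dv^{\pm1}(\Omega)$. In particular, the Gauss sums of $\D_\A$ are non-zero. Therefore
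\[
\tau_\A(M,\Gamma)=(-1)^{dn_-}(\det Q)^d\,\tau_{\D_\A}(M,\Gamma)=\hh(M)^d\,\tau_{\D_\A}(M,\Gamma).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Here $\D_\A=\D$ and $V'=V$. Part (a) and the decomposition in (b) follow from Theorem~\ref{thm:split} and Propositions~\ref{prop:exterior} and~\ref{prop:fusion}.

If $\C$ is semisimple, then $H_0=H$ and $d=0$. Conversely, let $d=0$. Then $\varepsilon\circ\Lambda=\sum_Y\dim(Y)^2$, which is non-zero in characteristic zero \cite[Theorem~7.21.12]{EGNO}. So the cointegral $\lambda=\omega(\Lambda\otimes\id)$ is non-zero on the object $\unit$. On the projective cover $P$ of $\unit$ it factors as $P\to\unit\to P$, by the proof of Lemma~\ref{lem:blocks}. Naturality of $\lambda$ then shows that $P\to\unit$ splits. Thus $\unit$ is projective and $\C$ is semisimple.

For (c), we have $r_\fb\ne0$ by Lemma~\ref{lem:orth}(c). Put $\Omega'=\sum_\fb(\dim X_\fb/r_\fb)\ch_{X_\fb}$. A block that contains an object of non-zero dimension contains a simple one. So Lemma~\ref{lem:orth} gives $\lambda_0(\Omega'\ch_X)=\dim X$ for all $X\in\cS$. As $\cS$ is semisimple, this means that $\lambda_0\mu(\Omega'\otimes\id)=\varepsilon$ on $H_0$. The same identity then holds in $\D$, and \eqref{eq:orthD} gives $\Omega'=\sum_{Y\in I}\dim(Y)\ch_Y$. This is $\Omega$, or $\Omega/2$ if $\Pi$ occurs. In the latter case $\C$ is not semisimple, so only manifolds with $b_1=0$ contribute, and the scalar has no effect.
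\end{proof}

\section{Small quantum groups}\label{sec:uq}

In this section $\kk=\mathbb C$, and we prove Theorem~\ref{thm:C}. We find the semisimple factor in Section~\ref{subsec:uq-color} and the exponent in Section~\ref{subsec:uq-exponent}.

Let $\sQ$ be the root lattice, with $(\alpha,\alpha)=2$ for short roots, and let $\rho$ be the half-sum of the positive roots. By our assumptions on $\ell$, the form is non-degenerate on $\sQ/\ell\sQ$, and this group equals the weight lattice modulo $\ell$. The algebra $u=u_q(\fg)$ is a factorizable ribbon Hopf algebra of dimension $\ell^{\dim\fg}$ \cite{Lyu}. We take $\C$ to be its category of finite-dimensional modules.

\subsection{The semisimple factor}\label{subsec:uq-color}
The simple $u$-modules $L(\xi)$ are indexed by their highest weights $\xi\in\sQ/\ell\sQ$. They extend to simple modules over Lusztig's quantum group $U_q$, so their formal characters are invariant under the Weyl group. The endomorphism $\Phi_Y$ acts on $L(\xi)$ by the formal character of $Y$ evaluated at $q^{-2(\xi+\rho)}$. Weyl characters separate the Weyl group orbits in the torus. So Lemma~\ref{lem:blocks} recovers the known fact that the blocks are the orbits of the dot action on $\sQ/\ell\sQ$.

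By the linkage principle, the character of a simple $U_q$-module is an integer combination of Weyl characters from the same orbit. By the quantum dimension formula, the simple objects in singular blocks therefore have dimension zero. Each regular orbit has a unique representative in
\[
\mathsf A=\{\xi\in\sQ\mid 0<\langle\xi+\rho,\alpha^\vee\rangle<\ell\text{ for all }\alpha>0\}.
\]
For $\xi\in\mathsf A$, the Weyl module $V(\xi)$ is simple over $u$ and has non-zero dimension. We take these as the objects $X_\fb$.

By \cite{And}, the $U_q$-module $V(\xi)\otimes V(\xi)^*$ is a direct sum of modules $V(\nu)$ with $\nu\in\mathsf A$ and of indecomposable tilting modules of dimension zero. The module $V(0)=\unit$ occurs once, and each summand lies in a single block of $u$. Hence $r_\fb=1$. The color in Theorem~\ref{thm:B}(c) is thus $\sum_{\xi\in\mathsf A}\dim V(\xi)\cdot V(\xi)$, which is the color that defines $\tau_q^{P\fg}$ \cite{Le}. We conclude that
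\begin{equation}\label{eq:uq}
\tau_u(M)=\hh(M)^d\,\tau_q^{P\fg}(M)
\end{equation}
for some $d$.

\subsection{The exponent}\label{subsec:uq-exponent}
Regard $\Lambda$ as a linear form on $u$ and $\theta$ as a central element. We have $\theta^\ell=1$ on $V(\xi)$ for $\xi\in\mathsf A$. Applying \eqref{eq:uq} to surgery on the unknot with framing $-(\ell+1)$ gives
\begin{equation}\label{eq:ratio}
\Lambda(\theta^{-\ell-1})=(\ell+1)^d\,\Lambda(\theta^{-1}),\qquad\Lambda(\theta^{-1})\neq0 .
\end{equation}
We compute this ratio by deforming $u$.

Fix a logarithm of $q$. Let $U$ be the De Concini--Kac algebra modulo the $\ell$-th powers of the root vectors. For $s\in\mathbb C$, let $U_s$ be its quotient by the relations $K_\nu^\ell=q^{\ell s(\rho,\nu)}$ for $\nu\in\sQ$. Then $U_0=u$. The PBW basis identifies all the $U_s$ as vector spaces, with structure constants continuous in $s$. We use the following standard facts.
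\begin{enumerate}
\item[(i)] For small $s\neq0$, the algebra $U_s$ is semisimple. Its simple modules are the baby Verma modules $Z(\xi+s\rho)$, where $\xi$ runs over representatives of $\sQ/\ell\sQ$ \cite{DK}.
\item[(ii)] The coefficient of the PBW monomial $\prod_{\alpha>0}F_\alpha^{\ell-1}\prod_{\alpha>0}E_\alpha^{\ell-1}$ is a trace function $T_s$ on $U_s$ \cite{BGS}. Up to a scalar, $\Lambda(x)=T_0(K_{2\rho}^{\epsilon}x)$, where $\epsilon=\pm1$ depends on conventions \cite{Lyu,DGP}.
\item[(iii)] We have $\theta^{-1}=G\mathsf C$. Here $G$ is the element of the Cartan part of $u$ that acts on the weight $\nu$ by $q^{-(\nu,\nu+2\rho)}$, and $\mathsf C\in U$ is the truncated quantum Casimir element. On the weight space $\nu$ of a $U$-module of any complex highest weight $\xi$, it acts by $q^{(\nu,\nu+2\rho)-(\xi,\xi+2\rho)}$; see \cite[\S6.1]{Lus} and \cite{DGP}.
\end{enumerate}

Let $G_s$ and $J_s$ be the elements of the Cartan part of $U_s$ that act on the weight $\nu+s\rho$ as $G$ and $K_{2\rho}^\epsilon$ act on the weight $\nu\in\sQ$. For $m\geq1$ the function
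\[
f_m(s)=T_s\big(J_s(G_s\mathsf C)^m\big)
\]
is continuous, and $f_m(0)=\Lambda(\theta^{-m})$.

By (iii), $G_s\mathsf C$ acts on the weight space $\xi-\nu+s\rho$ of $Z(\xi+s\rho)$ by $q^{-(\xi,\xi+2\rho)-2s(\rho,\nu)}$. The trace of $J_s(G_s\mathsf C)^m$ on this module is therefore
\[
q^{-m(\xi,\xi+2\rho)+2\epsilon(\rho,\xi)}\,p(ms),\qquad\text{where}\quad
p(x)=\prod_{\alpha>0}\ \sum_{j=0}^{\ell-1}q^{-2j(x+\epsilon)(\rho,\alpha)}.
\]
Each $q^{2(\rho,\alpha)}$ is an $\ell$-th root of unity different from $1$. So each factor of $p$ has a simple zero at $x=0$, and $p$ vanishes there to order exactly $N$.

For small $s\ne0$, (i) and (ii) show that $T_s$ is a linear combination of the traces on the modules $Z(\xi+s\rho)$. The power of $q$ in front of $p(ms)$ depends only on $m$ modulo $\ell$. Hence
\[
f_{\ell+1}(s)=\frac{p((\ell+1)s)}{p(s)}\,f_1(s).
\]
Letting $s\to0$ gives $\Lambda(\theta^{-\ell-1})=(\ell+1)^N\Lambda(\theta^{-1})$. By \eqref{eq:ratio}, $d=N$. This proves Theorem~\ref{thm:C}. \qed

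\section{Questions and remarks}\label{sec:questions}

For an MTC $\C$, write $d(\C)$ and $\D(\C)$ for the data constructed above.

\subsection{Local modules and Witt equivalence}
The integer $d$ is not a Witt invariant. Indeed, the category of $u_q(\fg)$-modules is Witt equivalent to a pointed fusion category \cite[\S7.1]{SY}, while it has $d=N$. So passing to local modules over a commutative exact algebra can change $d$.

\begin{question}
Let $A$ be a haploid commutative exact symmetric Frobenius algebra in an MTC $\C$, so that $\C_A^{\mathrm{loc}}$ is an MTC by \cite{SY}. Is $d(\C_A^{\mathrm{loc}})\le d(\C)$, with equality exactly when $A$ is separable?
\end{question}

\subsection{Cohomology}
The cohomology ring of $u_q(\fg)$ is the ring of functions on the nilpotent cone \cite{GK}, which has dimension $2N$. Theorem~\ref{thm:C} therefore suggests the following.

\begin{question}
Is $2d(\C)$ the Krull dimension of $\mathrm{Ext}^\bullet_\C(\unit,\unit)$ for every MTC $\C$?
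\end{question}

\subsection{The odd line}
When $\C$ is not semisimple, the category $\D(\C)$ contains $\Pi$. We have not shown that this object splits off.

\begin{question}
Is $\D(\C)$ then always the Deligne product of $\sVec$ and a semisimple MTC?
\end{question}

\begin{thebibliography}{DGGPR}
\small

\bibitem[And]{And} H.~H. Andersen, \emph{Tensor products of quantized tilting modules}, Comm. Math. Phys. 149 (1992).

\bibitem[BMR]{BMR} C.~Beem, C.~Meneghelli and L.~Rastelli, \emph{Free field realizations from the Higgs branch}, J. High Energy Phys. (2019).

\bibitem[BGR]{BGR} J.~Berger, A.~M. Gainutdinov and I.~Runkel, \emph{Non-semisimple link and manifold invariants for symplectic fermions}, arXiv preprint (2023).

\bibitem[BKLT]{BKLT} Y.~Bespalov, T.~Kerler, V.~Lyubashenko and V.~Turaev, \emph{Integrals for braided Hopf algebras}, J. Pure Appl. Algebra 148 (2000).

\bibitem[BGS]{BGS} K.~A. Brown, I.~G. Gordon and C.~H. Stroppel, \emph{Cherednik, Hecke and quantum algebras as free Frobenius and Calabi--Yau extensions}, J. Algebra 319 (2008).

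\bibitem[Bru]{Bru} A.~Brugui\`eres, \emph{Cat\'egories pr\'emodulaires, modularisations et invariants des vari\'et\'es de dimension 3}, Math. Ann. 316 (2000).

\bibitem[BV]{BV} A.~Brugui\`eres and A.~Virelizier, \emph{Hopf diagrams and quantum invariants}, Algebr. Geom. Topol. 5 (2005).

\bibitem[CKS]{CKS} Q.~Chen, S.~Kuppum and P.~Srinivasan, \emph{On the relation between the WRT invariant and the Hennings invariant}, Math. Proc. Cambridge Philos. Soc. 146 (2009).

\bibitem[CYZ]{CYZ} Q.~Chen, C.-C. Yu and Y.~Zhang, \emph{Three-manifold invariants associated with restricted quantum groups}, Math. Z. 272 (2012).

\bibitem[DK]{DK} C.~De Concini and V.~G. Kac, \emph{Representations of quantum groups at roots of 1}, Progr. Math. 92, Birkh\"auser, 1990.

\bibitem[Del]{Del} P.~Deligne, \emph{Cat\'egories tensorielles}, Mosc. Math. J. 2 (2002).

\bibitem[DGGPR]{DGGPR} M.~De Renzi, A.~M. Gainutdinov, N.~Geer, B.~Patureau-Mirand and I.~Runkel, \emph{3-dimensional TQFTs from non-semisimple modular categories}, Selecta Math. 28 (2022).

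\bibitem[DGP]{DGP} M.~De Renzi, N.~Geer and B.~Patureau-Mirand, \emph{Nonsemisimple quantum invariants and TQFTs from small and unrolled quantum groups}, Algebr. Geom. Topol. 20 (2020).

\bibitem[EGNO]{EGNO} P.~Etingof, S.~Gelaki, D.~Nikshych and V.~Ostrik, \emph{Tensor categories}, Math. Surveys Monogr. 205, Amer. Math. Soc., 2015.

\bibitem[EO]{EO} P.~Etingof and V.~Ostrik, \emph{On semisimplification of tensor categories}, arXiv:1801.04409.

\bibitem[GR]{GR} A.~M. Gainutdinov and I.~Runkel, \emph{Projective objects and the modified trace in factorisable finite tensor categories}, Compos. Math. 156 (2020).

\bibitem[GK]{GK} V.~Ginzburg and S.~Kumar, \emph{Cohomology of quantum groups at roots of unity}, Duke Math. J. 69 (1993).

\bibitem[Hen]{Hen} M.~Hennings, \emph{Invariants of links and 3-manifolds obtained from Hopf algebras}, J. London Math. Soc. 54 (1996).

\bibitem[Ker97]{Ker97} T.~Kerler, \emph{Genealogy of nonperturbative quantum-invariants of 3-manifolds: the surgical family}, in Geometry and Physics (Aarhus, 1995), Dekker, 1997.

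\bibitem[Ker98]{Ker98} T.~Kerler, \emph{On the connectivity of cobordisms and half-projective TQFT's}, Comm. Math. Phys. 198 (1998).

\bibitem[Ker03]{Ker03} T.~Kerler, \emph{Homology TQFT's and the Alexander--Reidemeister invariant of 3-manifolds via Hopf algebras and skein theory}, Canad. J. Math. 55 (2003).

\bibitem[KL]{KL} T.~Kerler and V.~Lyubashenko, \emph{Non-semisimple topological quantum field theories for 3-manifolds with corners}, Lecture Notes in Math. 1765, Springer, 2001.

\bibitem[LR97]{LR97} S.~Lambropoulou and C.~P. Rourke, \emph{Markov's theorem in 3-manifolds}, Topology Appl. 78 (1997).

\bibitem[LR06]{LR06} S.~Lambropoulou and C.~P. Rourke, \emph{Algebraic Markov equivalence for links in three-manifolds}, Compos. Math. 142 (2006).

\bibitem[LW]{LW} R.~Laugwitz and C.~Walton, \emph{Constructing non-semisimple modular categories with local modules}, Comm. Math. Phys. 403 (2023).

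\bibitem[Le]{Le} T.~T.~Q. Le, \emph{Quantum invariants of 3-manifolds: integrality, splitting, and perturbative expansion}, Topology Appl. 127 (2003).

\bibitem[Lus]{Lus} G.~Lusztig, \emph{Introduction to quantum groups}, Progr. Math. 110, Birkh\"auser, 1993.

\bibitem[Lyu]{Lyu} V.~Lyubashenko, \emph{Invariants of 3-manifolds and projective representations of mapping class groups via quantum groups at roots of unity}, Comm. Math. Phys. 172 (1995).

\bibitem[McR]{McR} R.~McRae, \emph{Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras}, arXiv:2611.17732.

\bibitem[M\"ug]{Mug} M.~M\"uger, \emph{Galois theory for braided tensor categories and the modular closure}, Adv. Math. 150 (2000).

\bibitem[Oht]{Oht} T.~Ohtsuki, \emph{Invariants of 3-manifolds derived from universal invariants of framed links}, Math. Proc. Cambridge Philos. Soc. 117 (1995).

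\bibitem[OU]{OU} V.~Ostrik and A.~Utiralova, \emph{A non-semisimple Witt class}, arXiv:2602.10519.

\bibitem[RT]{RT} N.~Reshetikhin and V.~G. Turaev, \emph{Invariants of 3-manifolds via link polynomials and quantum groups}, Invent. Math. 103 (1991).

\bibitem[SS]{SS} T.~Shibata and K.~Shimizu, \emph{Modified traces and the Nakayama functor}, Algebr. Represent. Theory 26 (2023).

\bibitem[Shi17a]{ShiU} K.~Shimizu, \emph{On unimodular finite tensor categories}, Int. Math. Res. Not. (2017).

\bibitem[Shi17b]{Shi17} K.~Shimizu, \emph{The monoidal center and the character algebra}, J. Pure Appl. Algebra 221 (2017).

\bibitem[Shi19]{Shi19} K.~Shimizu, \emph{Non-degeneracy conditions for braided finite tensor categories}, Adv. Math. 355 (2019).

\bibitem[Shi23]{Shi23} K.~Shimizu, \emph{Ribbon structures of the Drinfeld center of a finite tensor category}, Kodai Math. J. 46 (2023).

\bibitem[SY]{SY} K.~Shimizu and H.~Yadav, \emph{Commutative exact algebras and modular tensor categories}, arXiv preprint (2024).

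\bibitem[Tak]{Tak} M.~Takeuchi, \emph{Finite Hopf algebras in braided tensor categories}, J. Pure Appl. Algebra 138 (1999).

\bibitem[Vir]{Vir} A.~Virelizier, \emph{Kirby elements and quantum invariants}, Proc. London Math. Soc. 93 (2006).

\end{thebibliography}

\end{document}
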